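\documentclass{amsart}

\usepackage{amssymb}

\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\cone}{cone}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Kt}{\widetilde{K}_0}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\newtheorem*{theorem}{Theorem}

\begin{document}
\title{Fixed Sets and the Finiteness Obstruction for Proper Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is constructed whose universal space for proper actions is finitely dominated but has no finite model. This solves a problem of L\"uck. The group has a subgroup of index $23$ with a finite classifying space. More generally, the finiteness obstruction of a universal space can be prescribed independently on each stratum of the filtration by conjugacy classes of fixed sets. The same construction gives a three-dimensional duality group whose dualizing module is not free abelian.
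\end{abstract}

\maketitle

\section{Introduction}

Every discrete group $\Gamma$ has a universal space for proper actions, written $E\Gamma(\ff)$, with $\ff$ standing for the finite subgroups. Theorems about the $K$- and $L$-theory of $\Z\Gamma$ often assume that this space has a {\it finite} model, that is, one with finitely many orbits of cells. Rosenthal's splitting theorems~\cite{rosK,rosL}, which extend those of Carlsson and Pedersen~\cite{cp} to groups with torsion, are examples. The condition that can be checked algebraically is weaker. L\"uck~\cite{luck} proved that there is a model with finite skeleta exactly when $\Gamma$ has finitely many conjugacy classes of finite subgroups $H$ and all the Weyl groups $W_\Gamma H=N_\Gamma H/H$ are finitely presented and of type $FP_\infty$. If there is a finite dimensional model as well, then $E\Gamma(\ff)$ is {\it finitely dominated}. He raised the problem of whether a finitely dominated $E\Gamma(\ff)$ always has a finite model~\cite[Problem 7.13]{luck}.

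For torsion free groups, this is the finitely presented case of Serre's question whether type $FP$ implies type $FL$. A counterexample there would contradict the conjectured vanishing of the reduced projective class group $\Kt(\Z\Gamma)$. In the presence of torsion, the obstructions to finiteness are elements
\[ w_H(E\Gamma(\ff))\in\Kt(\Z W_\Gamma H), \]
and these class groups are often non-zero. However, no universal space was known to have a non-zero obstruction; see the recent discussion by Heuts and Patchkoria~\cite[Section 2]{hp}. The closest earlier examples are those of Leary and Nucinkis~\cite{ln}, who found finite extensions of groups of type $F$ that have no finite model. Their groups violate L\"uck's criterion, so their universal spaces are not finitely dominated.

We show that the obstructions can be chosen at will. Suppose given
\begin{itemize}
\item a group $Q$ for which $EQ(\ff)$ has a finite model, such as a finite group;
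\item an element $x_H\in\Kt(\Z W_QH)$ for one $H$ in each conjugacy class of finite subgroups of $Q$.
\end{itemize}

\begin{theorem}
There is a group $\Gamma$, containing $Q$ as a retract, such that every finite subgroup of $\Gamma$ is conjugate into $Q$, the space $E\Gamma(\ff)$ is finitely dominated, and $w_H(E\Gamma(\ff))$ is the image of $x_H$ under the split injection $\Kt(\Z W_QH)\to\Kt(\Z W_\Gamma H)$. If some $x_H$ is non-zero, then $E\Gamma(\ff)$ has no finite model. If $Q$ is finite, then $\Gamma$ and the normalizers of its finite subgroups are virtually of type $F$.
\end{theorem}

Taking $Q=\Z/23$ answers L\"uck's question in the negative. In the torsion free case, the theorem shows that Serre's question for finitely presented groups is equivalent to the vanishing conjecture for groups of type $F$ (Corollary~\ref{serre}).

The construction has a second consequence. The dualizing module of a duality group is torsion free~\cite{be}, and it is an old question whether it must be free abelian; see~\cite{bieri,gm} for background. Theorem~\ref{duality} gives a counterexample of type $F$ in every dimension greater than two. We know of no earlier one. Dimension two, where the question belongs to the semistability problem~\cite{gm}, is not treated here.

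\subsection{A Brief Outline}

Our way of handling torsion resembles that of~\cite{rosL}. Equivariant comparisons are tested on the fixed sets of finite subgroups. A $K$- or $L$-theoretic obstruction is then evaluated along the filtration by conjugacy classes of fixed sets, where each stratum involves a single group ring. Rosenthal uses this to show that his obstruction vanishes on every stratum. We go the other way and place a chosen class on every stratum. His compactifications are not needed, and the stratified finiteness obstruction itself is older~\cite{luckbook}.

Following Wall~\cite{wall} and Mather~\cite{mather}, it is not hard to build a $Q$-complex $L$ with prescribed obstructions that is {\it periodic}, meaning that $Q\times\Z$ acts on it cocompactly. The difficulty is to put $L$ inside a universal space while keeping the rest of that space finite. For this we form the right-angled Artin group $A_L$ and let $\Gamma$ be the kernel of a homomorphism $A_L\rtimes(Q\times\Z)\to\Z$ that is non-trivial both on the Artin generators and on the period. The space $E\Gamma(\ff)$ then consists of a finite complex and one orbit of cylinders on $L$.

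Several known ideas enter this step. Semidirect products of this kind are the graph-wreath products of Kropholler and Martino~\cite{km}, and their Coxeter analogues occur in Davis's reflection group trick~\cite{davisbook}. The use of a kernel comes from Bestvina and Brady~\cite{bb}. The use of cell stabilizers on which the homomorphism is non-trivial is familiar from the work of Meier, Meinert and VanWyk~\cite{mmv}.

Section~\ref{finite} collects facts about finite complexes, Section~\ref{strata} defines the obstructions, and Section~\ref{building} describes the building on which our groups act. The main theorem is proved in Sections~\ref{proof} and~\ref{periodic}. Dualizing modules are the subject of Section~\ref{dual}.

\section{Preliminaries}

\subsection{Finite and Finitely Dominated Complexes}\label{finite}

A $\Gamma$-CW complex is {\it proper} if its isotropy groups are finite, and {\it homotopy finite} if it is $\Gamma$-homotopy equivalent to a finite $\Gamma$-CW complex. It is {\it finitely dominated} if its identity map factors, up to $\Gamma$-homotopy, through a finite $\Gamma$-CW complex. For the latter it is enough that some $\Gamma$-homotopy equivalence factors in this way. A proper complex is a model for $E\Gamma(\ff)$ if all finite subgroups have contractible fixed sets. Such a model is also a model for every subgroup of $\Gamma$. A group is of {\it type $F$} if it has a finite classifying space.

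Two standard facts will be used repeatedly~\cite[Chapter I]{luckbook}.

1. A $\Gamma$-map between proper $\Gamma$-CW complexes is a $\Gamma$-homotopy equivalence if it is a weak homotopy equivalence on the fixed sets of all finite subgroups. This is the equivariant Whitehead theorem; compare~\cite[Lemma 2.1]{rosL}.

2. The $\Gamma$-homotopy type of the double mapping cylinder of $X_1\leftarrow X_0\to X_2$ does not change when the maps are changed by $\Gamma$-homotopies, or when the spaces are replaced by $\Gamma$-homotopy equivalent ones. In particular, it is homotopy finite if $X_0$, $X_1$ and $X_2$ are.

The next two lemmas are also well known.

\begin{lem}\label{blowup}
Let $X$ be a finite $\Gamma$-CW complex, not necessarily proper. If $ES(\ff)$ has a finite model for every isotropy group $S$ of $X$, then $X\times E\Gamma(\ff)$ is homotopy finite.
\end{lem}

\begin{proof}
Put $\E=E\Gamma(\ff)$. If $X$ is obtained from $X'$ by attaching $\Gamma/S\times\mathbb{D}^k$, then $X\times\E$ is the double mapping cylinder of
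\[ X'\times\E\longleftarrow\Gamma\times_S(\partial\mathbb{D}^k\times\E)\longrightarrow\Gamma\times_S\E. \]
As an $S$-space, $\E$ is a model for $ES(\ff)$, and hence is homotopy finite. The lemma follows by induction on the number of orbits of cells.
\end{proof}

A simplicial action is {\it admissible} if the stabilizer of each simplex fixes all of its vertices.

\begin{lem}\label{flag}
Every finite proper $P$-CW complex is $P$-homotopy equivalent to a flag simplicial complex with a proper, cocompact and admissible action of $P$.
\end{lem}

\begin{proof}
Suppose that a cell $P/H\times\mathbb{D}^k$ is to be attached to an admissible simplicial complex $X$. The attaching map is determined by a map $\partial\mathbb{D}^k\to X^H$, which we make simplicial by a homotopy. For each coset $gH$, attach the simplicial mapping cylinder of the $g$-translate of this map, and cone off its free end. The result is again simplicial and admissible. After all cells have been treated, take the barycentric subdivision, which is a flag complex.
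\end{proof}

\subsection{Conjugacy Classes of Fixed Sets}\label{strata}

Let $X$ be a proper $\Gamma$-CW complex. Filter $X$ by the unions $\bigcup_{g\in\Gamma}X^{gHg^{-1}}$, adding larger subgroups before smaller ones, as in~\cite[Section 3.2]{rosL}. The stratum belonging to $H$ consists of the points with isotropy group conjugate to $H$. Its $H$-fixed part is $X^H-X^{>H}$, where $X^{>H}$ is the set of points whose isotropy group strictly contains $H$. Define
\[ C^H(X)=C_*(X^H,X^{>H}). \]
This is a complex of free $\Z W_\Gamma H$-modules, with one basis element for each cell of type $\Gamma/H$. A $\Gamma$-map preserves $X^H$ and $X^{>H}$, so $C^H$ is a functor on cellular $\Gamma$-maps that respects $\Gamma$-homotopies.

Suppose that $X$ is finitely dominated. Then $C^H(X)$ is a homotopy retract of a finite complex of finitely generated free modules. It is therefore chain homotopy equivalent to a finite complex $D_*$ of finitely generated projective modules. The class
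\[ w_H(X)=\sum_i(-1)^i[D_i]\in\Kt(\Z W_\Gamma H) \]
depends only on the chain homotopy type of $C^H(X)$, and such classes are additive in short exact sequences of complexes~\cite{ranicki}. It follows that $w_H(X)$ is a $\Gamma$-homotopy invariant, and that {\it $w_H(X)=0$ for every $H$ when $X$ is homotopy finite}.

\begin{lem}\label{sum}
Let $X$ be the double mapping cylinder of $X_1\leftarrow X_0\to X_2$, where all three $\Gamma$-CW complexes are proper, $X_1$ and $X_2$ are finite, and $X_0$ is finitely dominated. Then $X$ is finitely dominated and $w_H(X)=-w_H(X_0)$ for every finite $H$.
\end{lem}

\begin{proof}
Call the two maps $f_1$ and $f_2$, and write $X=M(f_1,f_2)$. Choose a finite complex $F$ and maps $u:X_0\to F$ and $j:F\to X_0$ with $ju\simeq1$. They induce maps
\[ M(f_1ju,f_2ju)\longrightarrow M(f_1j,f_2j)\longrightarrow M(f_1,f_2). \]
The composite is a $\Gamma$-homotopy equivalence, and the middle space is homotopy finite. Thus $X$ is finitely dominated. We may take $f_1$ and $f_2$ to be cellular. The quotient of $C^H(X)$ by the finitely generated free subcomplex $C^H(X_1)\oplus C^H(X_2)$ is then $C^H(X_0)$ shifted by one degree, which gives the formula.
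\end{proof}

\begin{lem}\label{induce}
Let $r:\Gamma\to Q$ be a retraction onto a subgroup, and let $H\leq Q$ be finite. Then the natural map $i_*:\Kt(\Z W_QH)\to\Kt(\Z W_\Gamma H)$ is split injective. If $L$ is a finitely dominated proper $Q$-CW complex, then $\Gamma\times_QL$ is finitely dominated and $w_H(\Gamma\times_QL)=i_*w_H(L)$.
\end{lem}

\begin{proof}
The map $r$ sends $N_\Gamma H$ into $N_QH$, so it induces a left inverse of $W_QH\to W_\Gamma H$. This splits $i_*$. Applying $r$ also shows that subgroups of $Q$ that are conjugate in $\Gamma$ are conjugate in $Q$. The cells of type $\Gamma/H$ in $\Gamma\times_QL$ are therefore exactly those induced from the cells of type $Q/H$ in $L$, and so
\[ C^H(\Gamma\times_QL)\cong\Z W_\Gamma H\otimes_{\Z W_QH}C^H(L). \]
Finally, a finite domination of $L$ induces one of $\Gamma\times_QL$.
\end{proof}

\subsection{The Right-Angled Building}\label{building}

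Let a group $P$ act admissibly on a flag complex $L$, which may be infinite. The {\it right-angled Artin group} $A=A_L$ has a generator $a_v$ for each vertex $v$ of $L$, and $a_v$ commutes with $a_{v'}$ whenever $v$ and $v'$ are adjacent. The group $P$ permutes the generators, and we put
\[ G=A\rtimes P. \]
Regard simplices as sets of vertices, and allow the empty simplex. For a simplex $\sigma$, the generators $a_v$ with $v\in\sigma$ span a subgroup $A_\sigma\cong\Z^{|\sigma|}$. Let $\B$ be the geometric realization of the set of cosets $aA_\sigma$, with $a\in A$, ordered by inclusion. The group $G$ acts admissibly on $\B$ by
\[ (b,p)\cdot aA_\sigma=b\,p(a)A_{p\sigma}. \]

\begin{lem}\label{fixed}
For every finite subgroup $H\leq G$, the fixed set $\B^H$ is contractible.
\end{lem}

\begin{proof}
If $L$ is finite, then $\B$ is a subdivision of a finite dimensional CAT(0) cube complex on which $G$ acts by isometries~\cite{cd,davis}. The fixed set of a finite group is non-empty and convex, hence contractible.

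In general, let $H'$ be the image of $H$ in $P$. Consider the finite full subcomplexes $L_0\subseteq L$ that are $H'$-invariant and large enough that $H\leq A_{L_0}\rtimes H'$. They form a directed family with union $L$. Each $A_{L_0}$ is a retract of $A$, so its building is a subcomplex of $\B$. Hence $\B^H$ is a directed union of contractible subcomplexes.
\end{proof}

Let $\B_k$ be the subcomplex spanned by the cosets $aA_\sigma$ with $|\sigma|\geq k$, so that $\B_0=\B$. The cosets strictly containing $aA_\sigma$ are the $aA_\tau$ with $\tau\supsetneq\sigma$. Therefore $\B_k$ is obtained from $\B_{k+1}$ by attaching, for each coset $aA_\sigma$ with $|\sigma|=k$, a cone on the barycentric subdivision of the link $\Lk\sigma$. The cosets with $\sigma=\emptyset$ form one orbit $G/P$, and $\Lk\emptyset=L$. Thus $\B$ is the double mapping cylinder of
\begin{equation}\label{cyl}
G/P\longleftarrow G\times_PL\longrightarrow\B_1.
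\end{equation}

Every simplex of $\B_1$ is an $A$-translate of a chain $A_{\sigma_0}<\dots<A_{\sigma_m}$ with $\sigma_0\neq\emptyset$. An element $(b,p)$ fixes this chain if and only if $b\in A_{\sigma_0}$ and $p\sigma_i=\sigma_i$ for all $i$. By admissibility, the stabilizer of the chain is the direct product
\begin{equation}\label{stab}
A_{\sigma_0}\times P_{\sigma_m},
\end{equation}
where $P_{\sigma_m}$ is the stabilizer of $\sigma_m$ in $P$. If $P$ acts cocompactly on $L$, then there are finitely many $G$-orbits of simplices in $\B$.

\section{The Main Theorem}

Fix a group $Q$ and a finite model $\E_Q$ for $EQ(\ff)$. Every finite subgroup of $Q$ fixes a vertex of $\E_Q$, so there are finitely many conjugacy classes of them. Choose a representative $H$ of each class and an element $x_H\in\Kt(\Z W_QH)$.

\begin{theorem}
There is a group $\Gamma$, containing $Q$ as a retract, such that every finite subgroup of $\Gamma$ is conjugate into $Q$, the space $E\Gamma(\ff)$ is finitely dominated, and $w_H(E\Gamma(\ff))$ is the image of $x_H$ under the split injection $\Kt(\Z W_QH)\to\Kt(\Z W_\Gamma H)$. If some $x_H$ is non-zero, then $E\Gamma(\ff)$ has no finite model. If $Q$ is finite, then $\Gamma$ and the normalizers of its finite subgroups are virtually of type $F$.
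\end{theorem}

For a prime $p$, Rim's theorem identifies $\Kt(\Z[\Z/p])$ with the ideal class group of the $p$-th cyclotomic field, and for $p=23$ this group has order three~\cite[Section 3]{milnor}. Take $Q=\Z/23$ and a non-zero $x_1$. The resulting group $\Gamma$ has a subgroup of index $23$ of type $F$ and a single conjugacy class of non-trivial finite subgroups. Its universal space is finitely dominated and has no finite model.

The obstruction can also have infinite order. Indeed, $\Kt(\Z[\Z/6\times\Z])$ contains $K_{-1}(\Z[\Z/6])\cong\Z$ as a summand~\cite{bass,carter}, and we may take $Q=\Z/6\times\Z$. For torsion free groups the theorem has the following consequence.

\begin{coro}\label{serre}
The following statements are equivalent.
\begin{enumerate}
\item[i.] Every group with a finitely dominated classifying space is of type $F$.
\item[ii.] $\Kt(\Z Q)=0$ for every group $Q$ of type $F$.
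\end{enumerate}
\end{coro}

\begin{proof}
If $Q$ is of type $F$ and $0\neq x_1\in\Kt(\Z Q)$, then the group $\Gamma$ of the theorem is torsion free and contradicts (i). Conversely, assume (ii) and let $B\Gamma$ be finitely dominated. Then $\Gamma\times\Z$ is of type $F$ by~\cite{mather}. Hence $\Kt(\Z\Gamma)$ vanishes, being a summand of $\Kt(\Z[\Gamma\times\Z])$, and $B\Gamma$ is homotopy finite by~\cite{wall}.
\end{proof}

\subsection{The Proof}\label{proof}

Put $P=Q\times\Z$. Let $L$ be a non-empty flag complex with a proper, cocompact and admissible action of $P$, and let $G=A_L\rtimes P$. Define a homomorphism $\chi:G\to\Z$ by
\[ \chi(a_v)=1\quad\text{for every vertex $v$},\qquad\chi(q,n)=n\quad\text{for $(q,n)\in P$}. \]
It is well defined because $P$ permutes the generators $a_v$. Set
\[ \Gamma=\ker\chi. \]
Then $\Gamma\cap P=Q$, and the projection $G\to P\to Q$ restricts to a retraction $r:\Gamma\to Q$.

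The main theorem follows from two results. The first says that $L$ is the only part of $E\Gamma(\ff)$ that can fail to be finite.

\begin{theo}\label{decomposition}
Every finite subgroup of $\Gamma$ is conjugate in $\Gamma$ to a subgroup of $Q$. There is a finite proper $\Gamma$-CW complex $M$ such that the double mapping cylinder of a diagram of $\Gamma$-maps
\begin{equation}\label{model}
\Gamma\times_Q\E_Q\longleftarrow\Gamma\times_QL\longrightarrow M
\end{equation}
is a model for $E\Gamma(\ff)$.
\end{theo}

\begin{proof}
If a subgroup $S\leq G$ satisfies $\chi(S)=\Z$, then $G=\Gamma S$. Consequently, for every $S$-space $Y$, the natural map $\Gamma\times_{\Gamma\cap S}Y\to G\times_SY$ is a $\Gamma$-homeomorphism. We apply this to the stabilizers of the building $\B$.

First, $\chi(P)=\Z$. By \eqref{cyl}, the $\Gamma$-space $\B$ is therefore the double mapping cylinder of
\begin{equation}\label{cyl2}
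\Gamma/Q\longleftarrow\Gamma\times_QL\longrightarrow\B_1.
\end{equation}

Second, each stabilizer \eqref{stab} contains a generator $a_v$, since $\sigma_0\neq\emptyset$, and so it too is mapped onto $\Z$. Thus every $G$-orbit of simplices in $\B_1$ is a single $\Gamma$-orbit, and {\it $\B_1$ is a finite $\Gamma$-CW complex}. The group $P_{\sigma_m}$ is finite, so it lies in $Q$. The isotropy groups of $\B_1$ in $\Gamma$ are therefore the $\Gamma$-conjugates of the groups
\[ (A_{\sigma_0}\cap\Gamma)\times P_{\sigma_m}\cong\Z^{|\sigma_0|-1}\times P_{\sigma_m}. \]
Such a group has the Euclidean space $\R^{|\sigma_0|-1}$ as a finite model for its universal space, and its finite subgroups lie in $Q$. By Lemma~\ref{fixed}, every finite subgroup of $\Gamma$ fixes a vertex of $\B$. This proves the first assertion.

Let $\E$ be any model for $E\Gamma(\ff)$. The product $\B\times\E$ is proper, so it is another model by Lemma~\ref{fixed}. By \eqref{cyl2}, it is the double mapping cylinder of
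\[ \Gamma\times_Q\E\longleftarrow\Gamma\times_Q(L\times\E)\longrightarrow\B_1\times\E. \]
As a $Q$-space, $\E$ is homotopy equivalent to $\E_Q$. The projection $L\times\E\to L$ is a map of proper $Q$-complexes that is a homotopy equivalence on the fixed set of every finite subgroup. Hence it is a $Q$-homotopy equivalence. Finally, $\B_1\times\E$ is $\Gamma$-homotopy equivalent to a finite complex $M$ by Lemma~\ref{blowup}, and $M$ is proper because it maps to $\E$. Making these three replacements gives \eqref{model}.
\end{proof}

The second result supplies the complex $L$. It is proved in Section~\ref{periodic}.

\begin{theo}\label{realize}
There is a flag complex $L$ with a proper, cocompact and admissible action of $Q\times\Z$ such that
\begin{enumerate}
\item[i.] $L^K$ is simply connected for every finite subgroup $K\leq Q$;
\item[ii.] $L$ is finitely dominated as a $Q$-CW complex;
\item[iii.] $w_H(L)=-x_H$ for each of the chosen subgroups $H$.
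\end{enumerate}
\end{theo}

\begin{proof}[Proof of the main theorem]
Form $\Gamma$ from the complex $L$ of Theorem~\ref{realize}. The two outer spaces in \eqref{model} are finite, and the middle one is finitely dominated. By Lemmas~\ref{sum} and~\ref{induce}, $E\Gamma(\ff)$ is finitely dominated and
\[ w_H(E\Gamma(\ff))=-w_H(\Gamma\times_QL)=-i_*w_H(L)=i_*x_H. \]
Since $i_*$ is injective, a non-zero $x_H$ rules out a finite model.

Now let $Q$ be finite, and take $\E_Q$ to be a point. The kernel $\pi$ of $r$ has index $|Q|$. It is torsion free, because finite subgroups of $\Gamma$ are conjugate into $Q$. Let $K\leq Q$, and let $C\leq\pi$ be the centralizer of $K$ in $\pi$. If $g\in\pi$ normalizes $K$, then applying $r$ shows that $g$ centralizes $K$. So $C=\pi\cap N_\Gamma K$ has finite index in $N_\Gamma K$. We show that $C$ is of type $F$; the case $K=1$ is the statement about $\Gamma$.

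Identify $\Gamma\times_QL$ with $\pi\times L$, where $K$ acts on the first factor by conjugation. Taking $K$-fixed sets in \eqref{model} exhibits a contractible free $C$-complex as the double mapping cylinder of
\[ C\longleftarrow C\times L^K\longrightarrow M^K. \]
The complex $L^K$ is simply connected and finitely dominated, so it is homotopy finite~\cite{wall}. Suppose that $g\in\pi$ carries one $K$-fixed cell of $M$ to another. Then $kgk^{-1}$ does the same for every $k\in K$, and so $g\in C$, because $\pi$ acts freely. Hence $M^K/C$ embeds in the finite complex $M/\pi$. All three spaces in the diagram are thus homotopy finite $C$-complexes, and $C$ is of type $F$.
\end{proof}

\subsection{Prescribing the Strata}\label{periodic}

The complex of Theorem~\ref{realize} is the mapping telescope of a homotopy idempotent. The point to check is that the choices made on different strata do not interfere with one another.

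\begin{proof}[Proof of Theorem~\ref{realize}]
For each chosen $H$, represent $-x_H$ by the image of an idempotent endomorphism $e_H$ of a free module $(\Z W_QH)^{n_H}$. Pick a vertex $b_H\in\E_Q^H$. Attach $n_H$ cells $Q/H\times\mathbb{D}^2$ to $\E_Q$, each by the map that sends $gH\times\partial\mathbb{D}^2$ to $gb_H$. Doing this for all $H$ gives a finite proper $Q$-CW complex $F$.

For a finite $K\leq Q$, the fixed set $F^K$ consists of the contractible complex $\E_Q^K$ with $2$-spheres attached at points. It is therefore simply connected, and $\pi_2(F^K)=H_2(F^K)$ is free abelian on these spheres. The spheres of type $Q/H$ that lie in $F^H$ span a free submodule
\[ S_H=(\Z W_QH)^{n_H}\subseteq H_2(F^H). \]

Define a cellular $Q$-map $d:F\to F$ as follows. On $\E_Q$ it is the identity. If $s$ is a basis element of $S_H$, map the corresponding disc $H/H\times\mathbb{D}^2$ into $F^H$, with its boundary going to $b_H$, so as to represent $e_H(s)$. Then extend equivariantly. By equivariance, $d_*$ restricts to $e_H$ on $S_H$. Since $e_H^2=e_H$, the maps $d\circ d$ and $d$ represent the same element of $\pi_2(F^H,b_H)$ on each of these discs. Hence they are $Q$-homotopic relative to $\E_Q$.

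Let $T$ be the doubly infinite mapping telescope of $d$. It consists of copies $F_n$ of $F$, for $n\in\Z$, and a mapping cylinder of $d$ from each $F_n$ to $F_{n+1}$. With $\Z$ acting by translation, $T$ is a finite proper $(Q\times\Z)$-CW complex. By Lemma~\ref{flag}, it suffices to verify (i), (ii) and (iii) for $T$.

The fixed set $T^K$ is the telescope of $d$ on $F^K$. It is simply connected, which proves (i), and its homology is the direct limit of $H_*(F^K)$ under $d_*$.

Define a $Q$-map $u:T\to F$ to be $d$ on each $F_n$, and a homotopy from $d$ to $d\circ d$ on each cylinder. Let $j:F\to T$ be the inclusion of $F_0$. The map $ju$ sends a homology class $y\in H_*(F_n^K)$ to the class $d_*y\in H_*(F_0^K)$. Since $d_*$ is idempotent, both have the image $d_*y$ in $H_*(F_m^K)$ for $m>\max(n,0)$. Thus $ju$ induces the identity on $H_*(T^K)$. By (i), it is a homotopy equivalence on every $T^K$, and hence a $Q$-homotopy equivalence. This proves (ii).

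Finally, $T$ contains $\E_Q\times\R$, which is homotopy finite as a $Q$-complex. The quotient $C^H(T)/C^H(\E_Q\times\R)$ involves only the new cells of type $Q/H$, and it is the algebraic telescope of $e_H$ on $S_H$, placed in degrees $2$ and $3$. Its only homology is the direct limit of $S_H$ under $e_H$, in degree $2$. This limit is the projective module $e_HS_H$, so the quotient is chain homotopy equivalent to $e_HS_H$ concentrated in degree $2$. Therefore $w_H(T)=[e_HS_H]=-x_H$, which is (iii).
\end{proof}

\subsection{Dualizing Modules}\label{dual}

So far the periodic complex has been finitely dominated. When it is not, it leaves a trace in the cohomology of the ambient group $G$. By the criterion of Bieri and Eckmann~\cite{be}, \cite[Theorem VIII.10.1]{brown}, a group $G$ of type $F$ is a {\it duality group} of dimension $n$ if and only if $H^i(G;\Z G)=0$ for $i\neq n$ and $D=H^n(G;\Z G)$ is torsion free. In this case $D$ is the {\it dualizing module}. The calculation below is modeled on those for finitely generated right-angled Artin groups in~\cite{bm,jm}.

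\begin{theo}\label{duality}
For every $n\geq3$, there is a duality group of type $F$ and dimension $n$ whose dualizing module contains $\Z[1/2]$ as a subgroup. In particular, this module is not free abelian.
\end{theo}

\begin{proof}
It is enough to treat $n=3$, since taking the product with $\Z^{n-3}$ shifts $H^*(G;\Z G)$ by $n-3$ degrees.

Let $Y$ be the mapping torus of the map $z\mapsto z^2$ of the circle, and let $Y\to S^1$ be the projection. Triangulate $Y$, subdivide barycentrically, and let $L$ be the infinite cyclic cover determined by the projection. Then $L$ is a flag complex with a free cocompact action of $P=\langle t\rangle\cong\Z$. Locally, $L$ is a plane or the product of a tripod with a line. So the link of a vertex is a connected graph, the link of an edge is a non-empty finite set, and the link of a triangle is empty. It follows that for $|\sigma|=k\geq1$, the cohomology of the pair $(\cone\Lk\sigma,\Lk\sigma)$ is finitely generated, free abelian, and concentrated in degree $3-k$.

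The group $G=A_L\rtimes P$ is torsion free. It acts cocompactly on the contractible complex $\B$, with finitely generated free abelian stabilizers. By Lemma~\ref{blowup}, it is of type $F$.

Write $H^*_G$ for the cohomology of the Borel construction, so that $H^*(G;\Z G)=H^*_G(\B;\Z G)$. We use the filtration $\B=\B_0\supseteq\B_1\supseteq\B_2\supseteq\B_3\supseteq\B_4=\emptyset$ of Section~\ref{building}. For $k\geq1$,
\[ H^*_G(\B_k,\B_{k+1};\Z G)\cong\bigoplus_\sigma H^*_{A_\sigma}(\cone\Lk\sigma,\Lk\sigma;\Z G), \]
where $\sigma$ runs through the finitely many $P$-orbits of simplices with $|\sigma|=k$. The group $A_\sigma\cong\Z^k$ acts trivially on the link, and $H^*(A_\sigma;\Z G)$ is free abelian and concentrated in degree $k$. By the K\"unneth formula, each summand is free abelian and concentrated in degree $3$. The long exact sequences of the filtration show that the same holds for $H^*_G(\B_1;\Z G)$.

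The remaining term is
\[ H^*_G(\B,\B_1;\Z G)\cong H^*_P(\cone L,L;\Z G). \]
It is the cohomology, with coefficients in $\Z G$, of the algebraic mapping cone of $C_*(L)\to C_*(\R)$ over $\Lambda=\Z[t^{\pm1}]$. Give $Y$ the cell structure of the presentation $\langle c,t\mid tct^{-1}c^{-2}\rangle$, so that the projection collapses $c$. The chain map is then surjective, and its kernel is spanned by the lifts of the $2$-cell and of $c$, with boundary map $t-2$. The mapping cone is therefore equivalent to
\[ \Lambda\xrightarrow{\ t-2\ }\Lambda \]
in degrees $3$ and $2$. Since $\Z G$ is a free $\Lambda$-module, $t-2$ acts injectively on it, and the cokernel is a non-empty direct sum of copies of $\Lambda/(t-2)\cong\Z[1/2]$. So this term is also concentrated in degree $3$.

The long exact sequence of the pair $(\B,\B_1)$ now shows that $H^i(G;\Z G)=0$ for $i\neq3$, and that there is an exact sequence
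\[ 0\longrightarrow\bigoplus\Z[1/2]\longrightarrow H^3(G;\Z G)\longrightarrow H^3_G(\B_1;\Z G)\longrightarrow0 \]
whose last term is free abelian. Hence $H^3(G;\Z G)$ is torsion free and contains $\Z[1/2]$.
\end{proof}

\end{document}
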